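\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newenvironment{pf}
{\begin{trivlist} \item \noindent{\sc Proof. }}
{{\hfill $\Box$} \end{trivlist}}
\newenvironment{pfof}[1]
{\begin{trivlist} \item \noindent{\sc Proof of\ #1. }}
{{\hfill $\Box$} \end{trivlist}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\prob}{{\mathbf P}}
\newcommand{\expe}{{\mathbf E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}

\newcounter{mycount}
\newenvironment{mylist}{\begin{list}{{\rm (\roman{mycount})}}%
{\usecounter{mycount}\itemsep 0pt}}{\end{list}}

\newcommand{\dof}{\bf}

\begin{document}

\title{The Critical Window for Bootstrap Percolation in Three Dimensions}
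\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Occupy the sites of $\{1,\ldots,L\}^3$ independently with probability
$p$, and then repeatedly add any site that has three neighbours already
present. The threshold for filling the cube is known to be asymptotic
to $\lambda/\log\log L$, where $\lambda\approx 0.4039$. We study the
transition on its own scale, which we identify as
$w(L)=\lambda/[3\log L\,(\log\log L)^2]$. The critical window has width
$O(w(L))$ for all $L$, with an optimal constant. Along a set of $L$ of
density one on the $\log\log$ scale, the filling probability at
distance $xw(L)$ from the median converges to $1-2^{-e^x}$. We also
prove that filling is asymptotically equivalent to the presence of a
small internally spanned cube, find the limiting profile in $L$ at
fixed $p$, and determine the amount of noise needed to decorrelate the
filling event. In particular this proves the three-dimensional case,
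for cubes, of a noise sensitivity conjecture of Bartha and Pete.
\end{abstract}

\section{Introduction}

Elements of $\Z^3$ are called {\dof sites}. A set $V\subseteq\Z^3$ is
{\dof closed} if no site outside $V$ has three or more nearest
neighbours in $V$. Write $\langle W\rangle$ for the smallest closed set
containing $W$. This is the final state of the {\dof standard bootstrap
percolation model} started from $W$.

Under $\prob=\prob_p$, let $X$ contain each site independently with
probability $p$. Its elements are {\dof occupied}. A cube $Q$ is
{\dof internally spanned} (i.s.) if $\langle X\cap Q\rangle=Q$. Put
$$Q(L):=\{1,\ldots,L\}^3,\qquad
I(L,p):=\prob_p\big(Q(L)\text{ is i.s.}\big).$$
Define $p_\alpha(L)$ by $I(L,p_\alpha(L))=\alpha$, and let
$L_c(p):=\min\{L:I(L,p)\geq 1/2\}$. Balogh, Bollob\'as and Morris
\cite{bbm} (see also \cite{bbdm}) proved that for each
$\alpha\in(0,1)$,
\begin{equation}\label{bbm}
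p_\alpha(L)\sim\frac{\lambda}{\log\log L},\qquad
\lambda:=\int_0^\infty g(z)\,dz\approx 0.4039 .
\end{equation}
Here $g(z):=-\log\beta(e^{-z})$, and $\beta(v)$ is the positive root of
$\beta^2=(1-v^2)\beta+(1-v)v^2$.

Say that a set $\cL$ of positive integers has {\dof density one} if the
sum of $1/(L\log L)$ over $L\in[2,n]\setminus\cL$ is $o(\log\log n)$.

\begin{thm}\label{main}
Let
$$w(L):=\frac{\lambda}{3\log L\,(\log\log L)^2}.$$
\begin{mylist}
\item For all $0<\alpha<\alpha'<1$,
$$\limsup_{L\to\infty}\frac{p_{\alpha'}(L)-p_\alpha(L)}{w(L)}
\leq\log\frac{\log(1-\alpha')}{\log(1-\alpha)}.$$
\item There is a set $\cL$ of density one such that for every real $x$,
$$I\big(L,\;p_{1/2}(L)+x\,w(L)\big)\to 1-2^{-e^x}
\quad\text{as }L\to\infty\text{ in }\cL.$$
In particular, equality holds in {\rm(i)}.
\end{mylist}
\end{thm}

When $L$ is varied instead of $p$, no exceptional set is needed.

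\begin{thm}\label{nucleation}\
\begin{mylist}
\item For every $x>0$ we have
$I(\lfloor xL_c(p)\rfloor,p)\to 1-2^{-x^3}$ as $p\to0$.
\item Fix $\epsilon\in(0,1)$, and let $L\to\infty$ with $I(L,p)$
bounded away from $0$ and $1$. With probability tending to $1$, the
cube $Q(L)$ is i.s.\ if and only if it contains an i.s.\ cube of side
$\lfloor L^\epsilon\rfloor$.
\end{mylist}
\end{thm}

Let $X^t$ be obtained from $X$ by resampling each site independently
with probability $1-e^{-t}$. Let $\kappa_L(t)$ be the correlation, at
$p=p_{1/2}(L)$, between the events that $Q(L)$ is i.s.\ in $X$ and in
$X^t$.

\begin{thm}\label{noise}
For every $x>0$,
$$\limsup_{L\to\infty}\;\kappa_L\Big(\frac{x}{3\log L\,\log\log L}\Big)
\leq 2^{e^{-x}}-1,$$
and along $\cL$ the correlation converges to this bound. Consequently
$\kappa_L(t_L)\to0$ whenever $t_L\log L\,\log\log L\to\infty$.
\end{thm}

\subsubsection*{Remarks}

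The order of magnitude of the threshold was found by Aizenman and
Lebowitz \cite{al} for two-neighbour models, and by Cerf and Cirillo
\cite{cc} and Cerf and Manzo \cite{cm} for higher thresholds. Holroyd
obtained the leading constant in two dimensions \cite{h2}, and then for
the modified model in every dimension \cite{hd}. The latter paper asked
for the corresponding result for the standard model, which was supplied
in \cite{bbm,bbdm}, and for a finer understanding of finite-size
effects. The convergence in (\ref{bbm}) is slow: by a result of Uzzell
\cite{uzzell}, the error is at least of order $(\log\log L)^{-3/2}$.
This is far larger than $w(L)$, so Theorem \ref{main} has to be centred
at the median.

For the two-neighbour model, Balogh and Bollob\'as \cite{bb} bounded
the window using the theorem of Friedgut and Kalai \cite{fk}. In two
dimensions, Gravner and Holroyd \cite{gh} found the order of the window
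in $L$, and Hartarsky and Teixeira \cite{ht} proved a strong form of
locality. For our model on a torus, the Friedgut--Kalai bound exceeds
$w(L)$ by a factor of order $\log\log L\,\log\log\log L$.

Bartha and Pete \cite{bp} proved noise sensitivity for the
two-neighbour model and conjectured it for higher thresholds. The
obstacle they identified is the lack of a statement such as Theorem
\ref{nucleation}(ii). With threshold two, clusters are boxes, and any
long cluster keeps growing. With threshold three, a long cluster might
be thin or porous, and the known necessary conditions for filling are
far from sufficient.

Our results have two limitations. We treat only three dimensions. We
also do not exclude a sparse set of $L$ for which the window is even
narrower than in Theorem \ref{main}(ii).

\subsubsection*{Proof outline}

A face of a filled box advances when a two-dimensional droplet, which
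we call an island, appears on it. If islands have density
$\rho\approx e^{-2\lambda/p}$, then a three-dimensional droplet has
probability about $e^{-M}$, where $M$ is a constant multiple of
$\rho^{-1/2}$. The transition occurs at $M\approx3\log L$. Formal
differentiation gives $-dM/dp\approx\lambda M/p^2\approx1/w(L)$.

An estimate of the form $e^{-M+o(M)}$ cannot be differentiated, because
$M$ changes by only $O(1)$ across the window. We therefore estimate the
probability that a droplet is present in both $X$ and $X^t$. This
probability is log-convex in $t$, and its slope at $t=0$ is a multiple
of the derivative in $p$. So a large deviation bound for one fairly
large $t$ controls the derivative at every $p$. We use this device
twice, first for islands and then for droplets.

It remains to show that a very long cluster really does lead to
filling. We prove that a filled cube of side polynomial in $1/p$,
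placed on such a cluster at a typical point, grows to supercritical
size. A sprinkling argument then shows that a long cluster almost
always meets such a cube.

\subsubsection*{Notation and conventions}

Distances and diameters are in the sup norm, and $W^{+a}$ is the set of
sites within distance $a$ of $W$. Connectivity is nearest-neighbour. A
{\dof box} is a product of integer intervals. Segments, rectangles and
planes are parallel to the axes. Let $H:=\{x:x_3<0\}$. The letters
$c,C$ denote positive constants independent of $p$, and $p$ is always
assumed small. We use the Harris and BK inequalities and Russo's
formula (see \cite{grimmett}), and Reimer's extension \cite{reimer} of
the BK inequality to arbitrary events in finite product spaces.

A finite connected set $W$ disjoint from $H$ is {\dof spanned over} $H$
if its sites can be ordered so that each is either occupied or has
three neighbours among $H$ and the earlier sites. With $H$ replaced by
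$\emptyset$ we say that $W$ is {\dof spanned}. When the sites are added
in order, every component along the way has the same property. Adding
one site to components of diameter less than $a$ gives diameter at most
$2a$. This yields the following form of a lemma from \cite{al}.

\begin{lemma}\label{al}
If $W$ is spanned (over $H$) and $1\leq a\leq\diam W$ is an integer,
then $W$ has a subset that is spanned (over $H$) and has diameter in
$[a,2a]$.
\end{lemma}

For an event $A$ depending on finitely many sites, let
$$S_t(A):=\prob(X\in A,\;X^t\in A).$$
Define $S_*(A)$ in the same way, but resampling all sites of the plane
$x_3=0$ and no others. Both resampling operators are positive
semidefinite. Hence $\sqrt{S_t}$ and $\sqrt{S_*}$ are subadditive over
unions, and $\prob(X\in A,X^t\in A')^2\leq S_t(A)S_t(A')$. The Fourier
expansion writes $S_t(A)$ as a nonnegative combination of exponentials
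in $t$. Together with Russo's formula this gives the standard facts
(see \cite{od}) that
\begin{equation}\label{convex}
t\mapsto\log S_t(A)\text{ is convex},\qquad
-\frac{d}{dt}S_t(A)\Big|_{t=0}=p(1-p)\frac{d}{dp}\prob_p(A),
\end{equation}
the second for increasing $A$.

Put $q:=-\log(1-p)$ and $f(z):=-\log(1-e^{-z})$. Both $f$ and $g$ are
decreasing and convex, and $g\leq f$. (For the convexity of $g$, write
$2\beta=1-v^2+\sqrt\Delta$ with $\Delta=1+2v^2-4v^3+v^4$. Then
$\Delta''\leq4(1-v^2)\leq4\sqrt\Delta$ on $[0,1]$, so the decreasing
function $\beta$ is concave.)

A square is {\dof 2-i.s.}\ if its occupied sites fill it under the
planar two-neighbour rule. By \cite{al}, for a square of any side $n$,
\begin{equation}\label{planar}
\prob(\text{it is 2-i.s.})\geq
\max\big\{e^{-C/p},\;1-C\exp(-ne^{-C/p})\big\}.
\end{equation}
Finally, we fix the lengths
$$s:=\lceil p^{-3}\rceil,\quad h:=\lceil p^{-7}\rceil,\quad
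b:=\big\lfloor h\sqrt{\log(1/p)}\big\rfloor,\quad
N:=10\big\lceil\exp p^{-3/2}\big\rceil .$$

\section{Barriers}

Call a family of boxes {\dof separated} if their mutual distances are
at least $3$. A site outside such a family has at most one neighbour in
it. Therefore
\begin{equation}\label{two}
\text{the union of two separated families of boxes is closed.}
\end{equation}
Infinite boxes, such as $H$, are allowed here. To {\dof merge} a finite
family at range $a$ is to replace two boxes at distance less than $a$
by their bounding box, for as long as possible. The sum of
$\diam R+a$ over the boxes $R$ does not increase under this operation.
Covering arguments of this kind come from \cite{al,bsu}.

Let $k\geq2000$ be a constant, and $K:=100k^2$. We take $k=2000$ except
in the proof of Theorem \ref{two-dim}. A {\dof spot} is an occupied
site with at least $k$ occupied sites within distance $K$. A
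{\dof pair} consists of two occupied sites at distance at most $2$. By
selecting spots more than $2K$ apart, we see that
\begin{equation}\label{spots}
\prob(U\text{ contains at least $j$ spots})\leq p^{cj}
\qquad\text{if }|U|\leq p^{2-k}.
\end{equation}

Take finitely many occupied sites that are not spots. Replace each such
$x$ by either $\{x\}$ or $x^{+2k}$, and merge at range $3$. We call the
resulting separated family {\dof dust}. Every dust box has diameter at
most $k(4k+3)\leq K/10$. Indeed, otherwise some box is formed from at
least $k$ sites. The first such box is formed from at most $2k$ sites,
so it has diameter at most $K$, and its sites are spots.

\begin{lemma}\label{barrier}
Let $Y\subseteq X$ be finite and contain $j$ spots.
\begin{mylist}
\item Let $a\geq0$, and let $Z$ be the union of the sets $x^{+a}$ over
the spots of $Y$ and $x^{+2k}$ over its other sites. Every component of
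$\langle Z\rangle$ has diameter at most $(2a+K)j+K$.
\item If all spots of $Y$ have $x_3\geq2$, then every component of
$\langle Y\cup H\rangle\setminus H$ has diameter at most $K(j+1)$.
\item If $W$ is spanned over $H$ and $Y=X\cap W$, then the third
coordinates of the sites of $W$ differ by at most $2j+K(j+1)$.
\end{mylist}
\end{lemma}

\begin{pf}
For (i), merge the cubes around the spots at range $K$, and form dust
from the other sites. The union is closed by (\ref{two}). Each dust box
touches at most one box of the first family and no other dust box,
which gives the bound. For (ii), do the same with $a=0$, adding $H$ to
the first family.

For (iii), choose a height $y$ at most $2j$ above the bottom of $W$
such that $W$ has no spot at height $y$ or $y+1$. Each component of
$W\cap\{x_3\geq y\}$ reaches height $y$. Now apply (ii) with the
half-space $\{x_3<y\}$.
\end{pf}

The first part of the next lemma uses the slices of thickness two from
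\cite{cc,cm}.

\begin{lemma}\label{slice}\
\begin{mylist}
\item Let $W$ be spanned, and let $\Gamma$ be a component of its
intersection with two adjacent planes. Then $\Gamma$ contains an
occupied site, and if $\diam\Gamma\geq2k$ it contains a spot. The same
holds for $W$ spanned over $H$ and the planes $x_3\in\{0,1\}$.
\item Let $\Phi$ be a rectangle in the plane $x_3=0$, and let $V$ be a
closed set containing $\Phi-e_3$. Suppose that
$\Gamma\subseteq V\cap(\Phi\cup(\Phi+e_3))$ is connected and meets
$\Phi$. Then $V$ contains the bounding rectangle of the projection of
$\Gamma$ to $\Phi$.
\end{mylist}
\end{lemma}

\begin{pf}
(i) Each site of $\Gamma$ has just one neighbour outside the two
planes. So $\Gamma$ is spanned under the two-neighbour rule, and its
first site is occupied. If $\diam\Gamma\geq2k$, the argument for Lemma
\ref{al} gives a subset $\Gamma'$, spanned under that rule, with
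diameter in $[2k,4k]$. Any two adjacent planes meeting $\Gamma'$
contain an occupied site of $\Gamma'$, namely its first site in them.
So $\Gamma'$ has at least $k$ occupied sites, and these are spots.

(ii) The set $V\cap\Phi$ is closed under the two-neighbour rule in
$\Phi$. Moreover, a site of $\Phi$ directly below a site of $\Gamma$
needs only one neighbour in $V\cap\Phi$. Following paths in $\Gamma$
shows that $V$ contains the projection. The projection is connected, so
its two-neighbour closure is its bounding rectangle.
\end{pf}

We will often use the following observation. Let $V$ and $\Phi$ be as
in (ii), with $X\cap\Phi\subseteq V$ and both sides of $\Phi$ at least
$s$. Suppose every segment of $s$ sites in $\Phi$ contains an occupied
site. Then, adding one row at a time,
\begin{equation}\label{fill}
\text{if $V$ contains a segment of $s$ sites in $\Phi$, then }
\Phi\subseteq V.
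\end{equation}

\section{Lower Bound}

An {\dof island} is a set spanned over $H$ that has diameter in
$[h,2h]$ and lies in $\{0\leq x_3\leq 2h\}$. It is {\dof at} the site
$z$ if $z$ is the projection of one of its sites to the plane $x_3=0$;
it then lies in $z^{+2h}$. Islands on other planes, with any of the six
orientations, are defined by symmetry.

A {\dof tile} is a square of side $b$. For a tile $\Phi$ in the plane
$x_3=0$, let $\cD$ be the event that the column $\Phi\times[0,2h]$
contains an island. Put
$$\rho:=\frac{\prob(\cD)}{b^2},\qquad \ell_2:=\frac1q,\qquad
\ell_3:=\rho^{-1/2},\qquad M:=3\ell_3\int_0^\infty f(x^2)\,dx.$$
Let $\cD'$ be the event that the closure of $\Phi-e_3$ and the occupied
sites of the column contains a segment of $s$ sites in $\Phi$.

\begin{lemma}\label{islands}
We have $\prob(\cD)\geq e^{-(2\lambda+o(1))/p}$ and
$\prob(\cD')\geq(1-o(1))\prob(\cD)$.
\end{lemma}

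\begin{pf}
Consider the process on $\{1,\ldots,n+1\}^2\times\{0,1\}$ with
threshold two in the lower layer and three in the upper layer. Lemma 8
of \cite{bbm} states that it fills $\{1,\ldots,n\}^2\times\{0\}$ with
probability at least $e^{-(2\lambda+o(1))/p}$, uniformly in $n$. Taking
$n=h+1$ and applying Lemma \ref{al} gives the first claim.

Suppose that the column contains an island $W$ but $\cD'$ fails. By
Lemma \ref{slice}(ii), each component of $W\cap\{x_3\leq1\}$ that meets
$\Phi$ has diameter less than $s$. By Lemma \ref{slice}(i), it lies in
the set $Z$ of Lemma \ref{barrier}(i), with $Y=X\cap W$ and $a=s$.
Sites of $W$ above $\Phi$ have no neighbour in $H$, so
$W\subseteq\langle Z\rangle$. Hence $W$ contains at least $p^{-3}$
spots. By (\ref{spots}) this has probability $o(\prob(\cD))$.
\end{pf}

Theorem \ref{two-dim} below gives the matching upper bound on
$\prob(\cD)$, so that
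\begin{equation}\label{scales}
\ell_3=e^{(\lambda+o(1))/p},\qquad M=e^{(\lambda+o(1))/p}.
\end{equation}
In particular $\ell_3=o(N)$ and $\log N=o(M)$.

Let $\cF_L$ be the event that every square of side $N$ in $Q(L)$ is
2-i.s. By (\ref{planar}), $\prob(\cF_L)\to1$ uniformly for
$\log L\leq M^2$. On $\cF_L$, a filled cube of side $N$ grows face by
face to fill any subcube of $Q(L)$ that contains it, using only the
occupied sites of that subcube.

\begin{lemma}\label{lower}
Fix $\epsilon>0$. If $(1+\epsilon)M/3\leq\log L\leq M^2$, then
$I(L,p)\to1$.
\end{lemma}

\begin{pf}
Require that $Q(b)$ be entirely occupied, and that every segment of $s$
sites in $Q(2N)$ contain an occupied site. For $b\leq n<N$, consider
the three faces added in turn in passing from $Q(n)$ to $Q(n+1)$. Each
contains $\lfloor n/b\rfloor^2$ disjoint tiles, and we require $\cD'$
to occur on at least one of them. By (\ref{fill}), these increasing
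events imply $Q(N)\subseteq\langle X\cap Q(2N)\rangle$. By the Harris
inequality and Lemma \ref{islands}, they all occur with probability at
least
$$\tfrac12\,p^{b^3}\exp\Big(-3b\sum_{i\geq1}
f\big((1-o(1))\rho b^2i^2\big)\Big)\geq e^{-(1+o(1))M}.$$
There are at least $e^{(1+\epsilon-o(1))M}$ disjoint copies of $Q(2N)$
in $Q(L)$. With high probability one of them succeeds and $\cF_L$
occurs.
\end{pf}

\section{Upper Bound}

Call a set {\dof large} if its diameter is at least $N/10$, and let
$\cA$ be the event that $Q(3N)$ contains a large spanned set. This
section proves the following two estimates.

\begin{thm}\label{two-dim}\
\begin{mylist}
\item $\prob(\cD)=e^{-(2\lambda+o(1))/p}$.
\item $S_t(\cD)\leq\prob(\cD)\,e^{-(2\lambda-o(1))t/p}$, uniformly for
$0\leq t\leq\sqrt p$.
\item $S_*(\cD)\leq e^{-(2\lambda+c)/p}$ for some $c>0$.
\end{mylist}
\end{thm}

\begin{thm}\label{three-dim}\
\begin{mylist}
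\item $\prob(\cA)\leq e^{-(1-o(1))M}$.
\item Let $\eta>0$. If $\tau>0$ is a sufficiently small constant and
$t=\tau p/(2\lambda)$, then for all sufficiently small $p$,
$$S_t(\cA)\leq\exp\big(-[1+(1-\eta)\tau/2]M\big).$$
\end{mylist}
\end{thm}

Both proofs use the following coarse growth process, which is a variant
of the hierarchies of \cite{h2}. Let $D\in\{2,3\}$ and $\ell=\ell_D$.
Fix $B\geq4$ and a small $\epsilon>0$. Partition $\Z^D$ into cubical
{\dof cells} of side $T$, where $1/\epsilon\leq T=o(\ell)$. Start with
at most $j$ {\dof seed} cells meeting a given cube of side $3B\ell$,
where
\begin{equation}\label{few}
j\leq4\epsilon\ell/\log\ell,\qquad Tj=o(\ell).
\end{equation}
A box made of cells has $2D$ adjacent {\dof slabs}, each one cell thick
and with the same cross-section as the box. A slab consists of $T$
{\dof layers}, oriented away from the box. Suppose we have a rule that
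declares certain layers {\dof open}. We repeat the following move.

If two boxes are within distance $10T$, replace the first such two (in
a fixed order) by their bounding box. Otherwise, add to some box an
adjacent slab all of whose layers are open, using the box that was last
changed if this is possible.

Stop when no move is available, or when
$n:=T\lfloor B\ell/(2T)\rfloor$ layers have been added. In the first
case the process is {\dof stuck}. In the second case we call its record
a {\dof history}. The layers $\Phi_1,\ldots,\Phi_n$ of a history are
disjoint, and we set $z_i:=|\Phi_i|/\ell^{D-1}$. Write
$o_\epsilon(\ell)$ for a quantity whose ratio to $\ell$ tends to zero
as first $p\to0$ and then $\epsilon\to0$, with $B$ fixed.

\begin{lemma}\label{history}\
\begin{mylist}
\item If the process is stuck, its boxes have diameter at most
$(B/2+o(1))\ell$.
\item There are $e^{o_\epsilon(\ell)}$ ways to choose a history and a
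set $J$ of all but at most $\epsilon\ell$ of its layers.
\item For each such choice we have $z_i\leq B^{D-1}$. If $\phi(z)$ is
$f(\theta z)$ or $g(\theta z)$ with $\theta\in[1/2,2]$, then
$$\sum_{i\in J}\phi(z_i)\geq
D\ell\int_0^{B/(2D)}\phi(x^{D-1})\,dx-o_\epsilon(\ell).$$
\end{mylist}
\end{lemma}

\begin{pf}
Let $\sigma$ be the sum of the side lengths of all current boxes. Seeds
and merges contribute $O(Tj)$ to $\sigma$, and each layer contributes
$1$. So $\sigma\leq i+o(\ell)$ after $i$ layers. This gives (i) and the
bound on $z_i$.

A box that cannot grow remains unable to grow until it is merged, so we
select a new box to work on at most $2j$ times. A history is determined
by the seeds, these selections and their times, and the direction of
each slab. Hence there are at most $(C\ell)^{Cj}(2D)^{n/T}$ histories,
and (ii) follows.

For (iii), renumber the layers in $J$ consecutively. The total volume
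of the boxes is at most $(\sigma/D)^D$. So with $a:=2\epsilon\ell$ and
$\Psi(x):=\ell\,(x/(D\ell))^D$,
\begin{equation}\label{partial}
z_1+\cdots+z_i\leq\Psi(i+a).
\end{equation}
Put $y_i:=\Psi'(i+a)$. By (\ref{partial}), every partial sum of the
sequence $z_i-y_i$ is at most $\Psi(a)\leq ay_1$. The numbers
$-\phi'(y_i)$ are positive and decreasing. Convexity and summation by
parts therefore give
$$\sum_i\phi(z_i)\geq\sum_i\phi(y_i)+\sum_i\phi'(y_i)(z_i-y_i)
\geq\sum_i\phi(y_i)-ay_1|\phi'(y_1)|.$$
The last term is at most
$2a\phi(y_1/2)=O(\epsilon\log(1/\epsilon))\ell$. Comparing
$\sum_i\phi(y_i)$ with an integral completes the proof.
\end{pf}

\begin{pfof}{Theorem \ref{two-dim}}
Take $D=2$, and fix $B$ and $\epsilon$. By Lemma \ref{al}, $\cD$
implies that one of polynomially many cubes $\Lambda$ of side $3B\ell$
contains a set $W$, spanned over $H$, with $\diam W\geq B\ell$. By
subadditivity we may fix $\Lambda$.

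Choose $k=k(\epsilon)$ so large that, outside an event of probability
$e^{-10\ell}$, the cube $\Lambda$ does not contain
$\epsilon\ell/\log\ell$ spots at mutual distances greater than $2K$.
This event is negligible for all three claims, and we discard it. Let
$T\geq\max\{10K,1/\epsilon\}$ be a constant. The seeds are the cells of
the plane $x_3=0$ that contain the projection of a spot of $W$. Then
(\ref{few}) holds. By Lemma \ref{barrier}(iii) the vertical extent of
$W$ is $o(\ell)$, so its projection has diameter at least $B\ell$.

\smallskip\noindent{\em Existence of a history.}
A layer is now a segment $\Phi$. Its {\dof three lines} are $\Phi$, the
next parallel segment in its direction of orientation, and $\Phi+e_3$.
Extend these by $2T$ at both ends. Call $\Phi$ open if the extended
lines contain an occupied site, or if there is a pair within distance
$K$ of them.

Suppose the process is stuck. Enlarge each final rectangle on each
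side up to, but not including, the first layer that is not open. Call
the results $R'$. Take the union of $H$, the columns
$R'\times[0,\infty)$, and the dust formed from the non-spots of
$X\cap W$ as singletons. A site outside this union has at most one
neighbour in each of the three parts. If it has neighbours in both $H$
and a column, then its remaining neighbours lie in the extended lines
of a layer that is not open. No dust box meets those lines, since a
dust box is an occupied singleton or contains a pair. So the union is
closed, and it contains $W$. Hence some $R'$ has diameter at least
$B\ell-K$, contradicting Lemma \ref{history}(i).

Thus all layers of some history are open. By subadditivity and Lemma
\ref{history}(ii) we may fix the history. Let $X'$ denote the resampled
configuration, with $X'=X$ for part (i). We must bound the probability
that all the layers are open in both $X$ and $X'$.

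\smallskip\noindent{\em Removing dependence.}
Call a slab exceptional if, for one of its layers, $X\cup X'$ has a
site in the extensions of the three lines, or a pair within distance
$K$ of the extended lines. The expected total number of such sites and
pairs is $O(1)$, and each affects boundedly many slabs. So if there are
more than $\epsilon\ell/T$ exceptional slabs, there are
$r\geq c\ell$ disjoint such sites or pairs. This has probability at
most $C^r/r!$, which is superexponentially small in $\ell$. We may
therefore fix the set $J$ of layers in non-exceptional slabs.

Consider one such slab, whose layers $A_1,\ldots,A_T$ have length
$z\ell$, and put $B_i:=A_i+e_3$. Each of these sets is vacant with
probability $e^{-z}$. Both $X$ and $X'$ must lie in the event
$$G:=\{A_i\cup A_{i+1}\cup B_i\text{ contains an occupied site, for
each }1\leq i<T\}.$$
These requirements are independent for different slabs. The two-term
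recurrence obtained by conditioning on $A_1\cup B_1$ gives, as in
\cite[Lemma 6]{bbm},
\begin{equation}\label{gap}
\prob(G)\leq e^{-(T-1)g(z)}.
\end{equation}
Multiply over the slabs and apply Lemma \ref{history}(iii). Letting
$p\to0$, then $\epsilon\to0$, then $B\to\infty$, we obtain the upper
bound in (i). The lower bound is in Lemma \ref{islands}.

\smallskip\noindent{\em Proof of (ii).}
First let $t$ be a small constant, and $B=t^{-1/4}$. In $X\cap X^t$,
each $A_i$ and $B_i$ is vacant with probability $e^{-\theta z}$, where
$\theta=e^{-t}+o(1)$. Suppose $X,X^t\in G$. Among the indices $i$ whose
constraint fails in $X\cap X^t$, choose a set $E$ with no two
consecutive elements such that $E\cup(E+1)$ covers them all.

Then $X\cap X^t$ satisfies $G$ once the sets $A_{i+1}$, $i\in E$, are
declared non-vacant. For given $E$ this has probability at most
$e^{-(T-1)g(\theta z)}(1-e^{-\theta z})^{-|E|}$. Also, for each
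$i\in E$, the set $A_i\cup A_{i+1}\cup B_i$ meets both $X\setminus X^t$
and $X^t\setminus X$. Given $X\cap X^t$, this has probability at most
$(10t^2z^2)^{|E|}$. Summing over $E$ and using $z\leq B$ gives
$$S_t(G)\leq\exp\big(-(T-1)[g(\theta z)-Ct^2B^2]\big),$$
with $C$ absolute. By Lemma \ref{history}(iii),
$$\liminf_{p\to0}\big(-p\log S_t(\cD)\big)\geq
2\int_0^{B/4}g(e^{-t}x)\,dx-Ct^2B^3=2\lambda(1+t)-o(t).$$
For $t'\leq t$, (\ref{convex}) gives
$S_{t'}(\cD)/\prob(\cD)\leq(S_t(\cD)/\prob(\cD))^{t'/t}$. Together with
(i), and since $t$ was arbitrarily small, this proves (ii).

\smallskip\noindent{\em Proof of (iii).}
Now the $A_i$ are resampled and the $B_i$ are kept. Given $X$, each
even $i<T$ with $B_i$ vacant contributes a factor $1-e^{-2z}$ to an
upper bound for the probability that $X'\in G$. Condition on $X\in G$
and on the states of all the $A_i$. The sets $B_i$ with $A_i$
non-vacant keep their original independent laws. Averaging over them
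gives a factor $1-e^{-3z}$ for each even $i<T$ with $A_i$ non-vacant.
The product of these factors is decreasing in $X$, so by the Harris
inequality,
$$S_*(G)\leq\prob(G)\,e^{-T\chi(z)},\qquad
\chi(z):=\tfrac13(1-e^{-z})e^{-3z}.$$
By (\ref{partial}), at least half of the first $\lfloor\ell\rfloor$
layers in $J$ have $z_i\leq1$. Choose $z_0>0$ with $g(z_0)\geq10$. If
$\ell/5$ of these layers have $z_i<z_0$, then
$\sum_Jg(z_i)\geq2\ell$, which suffices because $2\lambda<1$. Otherwise
$\sum_J\chi(z_i)\geq(\ell/5)\min_{[z_0,1]}\chi$. This gain does not
depend on $B$ or $\epsilon$, and (iii) follows.
\end{pfof}

\begin{pfof}{Theorem \ref{three-dim}}
Take $D=3$ and $T=b$, so that every layer is a union of tiles. Fix $B$
and $\epsilon$. By Lemma \ref{al}, and since $N^3=e^{o(\ell)}$, we may
fix a cube of side $3B\ell$ and consider the event that it contains a
spanned set $W$ with $\diam W\geq B\ell$.

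The seeds are the cells that meet a spanned subset of $W$ with diameter
in $[h,2h]$. By Lemma \ref{barrier}(i), there are at least $h/K-1$
spots within distance $2h$ of a seed. By (\ref{spots}), a given cell
has this property with probability at most $p^{ch}$, and the property
has a bounded range of dependence between cells. Let
$j:=\lfloor\ell/(T\log^{1/4}(1/p))\rfloor$. More than $j$ seeds occur
with probability at most $\exp(-c\ell\log^{1/4}(1/p))$. We discard this
event, so that (\ref{few}) holds.

\smallskip\noindent{\em Existence of a history.}
Call a layer $\Phi$ open if there is an island on its plane, with its
orientation, at a site within distance $2T$ of $\Phi$. Suppose the
process is stuck. Enlarge the boxes as in the previous proof, to boxes
$R'$ at mutual distances greater than $8T$.

Add the sites of $W$ to $\bigcup R'$ in order. We claim that at all
times each component either avoids the boxes and has diameter less than
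$h$, or contains one box $R'$ and lies in $R'^{+h}$. Consider the first
failure. If the offending component avoids the boxes, it is spanned and
has diameter in $[h,2h]$, so it is covered by seeds; this is absurd.
Otherwise it lies in $R'^{+(2h+1)}$, and it extends more than $h$
beyond some face of $R'$. The part beyond that face has a component of
diameter at least $h$, which is spanned over the half-space behind the
face. By Lemma \ref{al} this component contains an island. So the layer
next to that face is open, a contradiction.

The claim shows that $W\subseteq R'^{+h}$ for some $R'$, contradicting
Lemma \ref{history}(i). As before, we now fix a history, and bound the
probability that all its layers are open in both $X$ and $X^t$. For
part (i) we take $t=0$.

\smallskip\noindent{\em Removing dependence.}
Fix an orientation, and partition space into {\dof blocks} of side $h$.
For a block $F$, let $n(F)$ be the number of planes that carry an
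island of this orientation, in $X$ or in $X^t$, at a site of
$F^{+10h}$. We claim that
\begin{equation}\label{crowd}
\prob(n(F)\geq1)\leq Ch^3\rho,\quad
\prob(n(F)\geq2)\leq\rho^{1+c},\quad
\prob(n(F)\geq i)\leq p^{ci}.
\end{equation}
For the first bound, a tile contains $\lfloor b/(30h)\rfloor^2$
disjoint squares of side $30h$. So the column over one such square
contains an island with probability at most $Ch^2\rho$.

For the second, consider the event $\cD$ for two tiles on different
planes, each in either configuration. The event for the front tile does
not depend on the plane of the rear tile. Condition on both
configurations off that plane, and apply the Cauchy--Schwarz
inequality. The joint probability is at most
$\sqrt{\prob(\cD)S_*(\cD)}$. Now use Theorem \ref{two-dim}(i),(iii) and
sum over the $O(h^2)$ choices of planes.

For the third, Lemma \ref{barrier}(ii) shows that an island has either
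a spot in its first two planes or at least $h/K-1$ spots. Since
$n(F)\leq Ch$, the event $n(F)\geq i$ forces at least $ci$ spots near
$F$ in one configuration, and (\ref{spots}) applies.

Only $O((\ell/h)^3)$ blocks are relevant to the history. Call such a
block {\dof special} in either of two cases: if it is within distance
$10h$ of a cell boundary parallel to the orientation; or if, for some
layer $\Phi_i$ of this orientation, it meets
$\Phi_i^{+2T}\setminus\Phi_i$ in the plane of $\Phi_i$. Since $h=o(T)$,
there are $o((\ell/h)^3)$ special blocks. Let $Y$ be the sum of $n(F)$
over the relevant blocks that are special or have $n(F)\geq2$.

For fixed $\gamma>0$, the last two bounds in (\ref{crowd}) give
$\expe[e^{\gamma n(F)};n(F)\geq2]\leq\rho^{1+c/2}$. The blocks split
into boundedly many classes within which the $n(F)$ are independent.
Since $\ell^3\rho=\ell$, H\"older's inequality gives
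$\expe\,e^{\gamma Y}\leq e^{o(\ell)}$ for every fixed $\gamma$.

Call a layer exceptional if some island that makes it open, in either
configuration, is at a site whose block is special or has $n(F)\geq2$.
There are at most $CY$ exceptional layers of each orientation. So the
probability of more than $\epsilon\ell$ exceptional layers is
superexponentially small in $\ell$, and we may fix the set $J$ of
non-exceptional layers.

For $i\in J$, each configuration has an island in the column over a
tile of $\Phi_i$, at distance at least $7h$ from the sides of that
column. Islands chosen in this way for different $i\in J$ are disjoint,
as we now check.
\begin{itemize}\itemsep 0pt
\item If they have the same orientation and meet, then they lie on
different planes, so $n(F)\geq2$.
\item If their orientations are perpendicular, a common site would be
at distance at least $7h$ from all cell boundaries. It would then lie
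in both slabs, but slabs are disjoint.
\item If their orientations are opposite, the two slabs would be
adjacent and facing each other. Their boxes would then have been merged
before the later slab was added.
\end{itemize}
By Reimer's inequality, it remains to bound $\prod_{i\in J}\pi_i$. Here
$\pi_i$ is the probability that each of $X$ and $X^t$ satisfies $\cD$
on some tile of $\Phi_i$.

\smallskip\noindent{\em The cost of a layer.}
Let $a:=\prob(\cD)$, and let $\Phi_i$ have $r$ tiles, so that $z_i=ra$.
If $t=0$ then $\pi_i=1-(1-a)^r\leq\exp(-f((1+o(1))z_i))$. Lemma
\ref{history} gives (i), on letting $\epsilon\to0$ and $B\to\infty$.

For (ii), take $B=\tau^{-1/4}$. We have
$\pi_i=1-2(1-a)^r+(1-2a+a')^r$ with $a'=S_t(\cD)$. This is increasing
in $a'$, so by Theorem \ref{two-dim}(ii) we may replace $a'$ by
$(1-\tau+\tau^2)a$. Condition on there being no tile that succeeds in
both configurations. Then the probability that each configuration has
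a successful tile is at most $r^2(a-a')^2/(1-a')^2\leq2\tau^2z_i^2$.
Since $z_i\leq\tau^{-1/2}$, we obtain
$$1-\pi_i\geq(1-a')^r(1-2\tau^2z_i^2)\geq e^{-\theta z_i},
\qquad\theta:=1-\tau+6\tau^{3/2}.$$
Thus $\pi_i\leq e^{-f(\theta z_i)}$. Lemma \ref{history} now gives
$$\liminf_{p\to0}\frac{-\log S_t(\cA)}{M}\geq
\frac{\int_0^{B/6}f(\theta x^2)\,dx}{\int_0^\infty f(x^2)\,dx}
=\theta^{-1/2}-o(\tau)=1+\frac\tau2-o(\tau),$$
which is (ii).
\end{pfof}

For $L\geq N$, Lemma \ref{al} gives $I(L,p)\leq L^3\prob(\cA)$. Combine
this with Lemma \ref{lower}, using (\ref{bbm}) and (\ref{scales}) to
exclude $L<N$ and $\log L>M^2$. We conclude that
\begin{equation}\label{match}
3\log L\sim M
\end{equation}
if $L=L_c(p)$ and $p\to0$, or if $L\to\infty$ with $I(L,p)$ bounded
away from $0$ and $1$.

\section{Nucleation}

Theorem \ref{nucleation} is a consequence of the following statement.

\begin{thm}\label{local}
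Fix $\epsilon\in(0,1/2)$. Suppose that $p\to0$, that $3\log L\sim M$,
and that $L^\epsilon\leq L_0\leq L^{1-\epsilon}$. Pack $Q(L)$ with a
grid of $\lfloor L/L_0\rfloor^3$ disjoint cubes of side $L_0$. With
probability tending to $1$, the cube $Q(L)$ is i.s.\ if and only if one
of these cubes is i.s. Consequently
\begin{equation}\label{poisson}
I(L,p)=1-\exp\big(-(L/L_0)^3I(L_0,p)\big)+o(1).
\end{equation}
\end{thm}

\begin{pfof}{Theorem \ref{nucleation}}
Take $L_0=\lfloor\sqrt{L_c}\rfloor$. Applying (\ref{poisson}) to $L_c$
and to $L_c-1$ shows that $(L_c/L_0)^3I(L_0,p)\to\log2$. Applying it to
$\lfloor xL_c\rfloor$ then gives (i). Part (ii) follows from
(\ref{match}), Theorem \ref{local} and $\prob(\cF_L)\to1$.
\end{pfof}

The geometric input for Theorem \ref{local} is Lemma \ref{invade}
below. If a filled box cannot grow, a cluster cannot enter it through
the interior of a face. The cluster might still enter by creeping along
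the edges. We rule this out using local patterns called traps.

Let $\nu:=\lceil10p^{-1}\log(1/p)\rceil$ and
$m:=\lceil p^{-600}\rceil$. Consider the quadrant $\{x_2,x_3\geq1\}$,
whose edge runs along the first axis. The {\dof neck} at level $y$ is
the box $\{y,y+1\}\times[0,2\nu]^2$. Its {\dof collar} is the set of
sites of the quadrant with $x_1\in\{y,y+1\}$ that lie outside the neck
and have a neighbour in it. Call $(y,0,0)$ a {\dof trap} if the
following hold.
\begin{itemize}\itemsep 0pt
\item[(a)] No site within distance $1$ of the collar is occupied.
\item[(b)] Within distance $K$ of the collar there is no pair, and no
occupied site outside the quadrant.
\item[(c)] No spot within distance $10m$ of $(y,0,0)$ has
$|x_1-y|\leq2s$.
\item[(d)] For $y\leq i\leq y+s+1$, each of the segments
$\{i\}\times[1,\nu]\times\{0\}$ and $\{i\}\times\{0\}\times[1,\nu]$
contains an occupied site.
\end{itemize}
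Traps for other quadrants are defined by symmetry.

Condition (a) concerns at most $48(\nu+1)$ sites, so it has probability
at least $p^{490}$. Each of the other conditions has probability
$1-o(1)$. This remains so given (a), by the Harris inequality for (b)
and (c), and by independence for (d). Thus a site is a trap with
probability at least $p^{500}$. These events are independent at levels
$5s$ apart.

Call a site $z$ {\dof good} if the following hold within $z^{+4N}$.
\begin{itemize}\itemsep 0pt
\item[(G1)] Every segment of $s$ sites contains an occupied site.
\item[(G2)] Every $s$ by $N$ rectangle contains a 2-i.s.\ square of
side $s$.
\item[(G3)] Every cube of side $100m$ contains at most $p^{-2}$ spots.
\item[(G4)] Every segment of $m$ sites contains a trap for each
quadrant along it.
\end{itemize}
Each individual requirement fails with probability at most
$e^{-p^{-2}}$, by (\ref{planar}), (\ref{spots}) and the preceding
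paragraph. So with probability $1-o(1)$, all sites of a given cube of
side $N$ are good.

\begin{lemma}\label{invade}
Let $z$ be a good site that belongs to a large spanned set $W$. Then
$$V:=\big\langle W\cup z^{+50m}\cup(X\cap z^{+4N})\big\rangle$$
contains a cube of side $N$.
\end{lemma}

\begin{pf}
Let $R$ be a maximal box with $z^{+50m}\subseteq R\subseteq V$ and all
sides at most $N$. If one side equals $N$, then (G1), (G2) and
(\ref{fill}) allow any shorter side to be increased, so $R$ is the
required cube. Suppose instead that all sides are less than $N$. Then
none of the six outer faces of $R$ is contained in $V$. By
(\ref{fill}), $V$ contains no segment of $s$ sites in an outer face. We
will show that this prevents $W$ from being large at $z$.

\smallskip\noindent{\em Cutting the edges.}
Use (G4) to choose traps along each edge of $R$, dividing it into
intervals with lengths between $m$ and $4m$. In the coordinates used to
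define traps, surround the edge by a tube of cross-section $[0,s]^2$.
Delete from this tube the two levels $y,y+1$ of each chosen trap. At
each corner of $R$, replace the three portions of tube that meet there
by their bounding box. Call the resulting boxes {\dof pieces}. Two
pieces are at distance at least $m/2$, unless they lie on the two sides
of a chosen trap.

\smallskip\noindent{\em The sites of $W$ on the faces.}
Let $x\in W$ lie in an outer face $\Phi$, and let $\Phi'$ be the next
parallel rectangle outwards. Let $\Gamma$ be the component of $x$ in
$W\cap(\Phi\cup\Phi')$. By Lemma \ref{slice}(ii), $\diam\Gamma<s$.

If the projection of $\Gamma$ avoids the rim of $\Phi$, then $\Gamma$
is a component of the intersection of $W$ with two whole planes. By
Lemma \ref{slice}(i), $x$ is then within distance $s$ of a spot in
$\Gamma$, or within distance $2k$ of an occupied non-spot in $\Gamma$.

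Otherwise $x$ lies in one of the tubes, so it is in a piece or at a
level of a chosen trap. In the latter case $V$ contains the segment of
$\Phi$ joining $x$ to the nearby rim, by Lemma \ref{slice}(ii). If this
segment had at least $\nu$ sites, (d) would extend it along the edge to
a rectangle of length $s$ in $V\cap\Phi$. This is impossible, so $x$
lies in the neck.

\smallskip\noindent{\em A barrier.}
Let $Z_1$ be obtained by merging, at range $3$, the pieces and the
cubes $x^{+s}$ around the spots $x\in R^{+2}$. Let $Z_2$ be the dust
formed from the occupied non-spots of $R$, as singletons, and from
those of the rectangles $\Phi,\Phi'$, enlarged by $2k$. Let $Z$ be the
union of $Z_1$, $Z_2$ and the chosen necks. Then $Z$ contains
$X\cap R$, and we have just seen that it contains every site of $W$ on
the outer faces.

A site of $R\setminus Z$ has at most one neighbour in each of $Z_1$,
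$Z_2$ and the necks. If it has one in a neck, then it lies in the
collar, because the two ends of the neck are covered by pieces. By (a)
and (b), it then has no neighbour in $Z_2$. So no site of
$R\setminus Z$ has three neighbours in $Z$. Induction along the
ordering of $W$ gives $W\cap R\subseteq Z$.

\smallskip\noindent{\em The size of the barrier.}
In forming $Z_1$, first merge the cubes around the spots among
themselves. Their diameters stay below $p^{-6}$. Indeed, the first box
to violate this would have diameter at most $2p^{-6}+3$. By (G3) it
would be formed from at most $p^{-2}$ cubes, and so have diameter at
most $p^{-2}(2s+3)<p^{-6}$.

Now include the pieces. By the same argument, until two pieces are
merged, the box containing a piece stays within distance $p^{-6}$ of
that piece. So the first two pieces to be merged would lie on the two
sides of a trap. By (c), every cube absorbed by either of them avoids
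the two levels of that trap. Boxes on opposite sides of these levels
are at distance at least $3$, and are not merged. Hence no two pieces
are ever merged.

Since $z^{+50m}\subseteq R$, the cube $z^{+m}$ meets no neck and no box
of $Z_1$ that contains a piece. By (G3), it meets at most $p^{-2}$
other boxes of $Z_1$, with total diameter at most $p^{-6}$. Dust boxes
do not touch one another. So every connected subset of $Z\cap z^{+m}$
has diameter at most $p^{-6}+K(p^{-2}+1)<m$. But $W\cap z^{+m}$ has a
connected subset of diameter at least $m$, a contradiction.
\end{pf}

For the rest of this section, cells have side $N$, and two cells are
adjacent if they are at distance $1$. Given a cell $u$, we explore as
follows. Initially $U$ is the union of $u$ and its $26$ adjacent cells.
If some unexplored cell is adjacent to a cell that meets a large
spanned subset of $U$, add the first such cell to $U$, and repeat.

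For an integer $v$, let $\cE_u$ be the event that $U$ reaches $v$
cells. This event is increasing, since the final set $U$ of the
unstopped exploration is increasing in $X$. For $v>27$ we have
$\prob(\cE_u)\leq\prob(\cA)$. Let $\cN_u$ be the event that
$\langle X\cap u^{+2vN}\rangle$ contains a cube of side $N$.

The next proof uses the fact, familiar from decision tree bounds such
as that of O'Donnell and Servedio \cite{os}, that an event decided by
few queries is insensitive to small changes in $p$.

\begin{lemma}\label{sprinkle}
If $\log v\geq\gamma M$ for a constant $\gamma>0$, then
$$\prob(\cE_u\setminus\cN_u)\leq Cv^{-1/10}\,\prob(\cA)+e^{-2M}.$$
\end{lemma}

\begin{pf}
Put $\delta:=v^{-3/4}$ and $p':=p-4\delta$. The exploration decides
$\cE_u$ by querying at most $n:=vN^3=v^{1+o(1)}$ sites. Pad it to make
exactly $n$ queries, so that the answers are independent Bernoulli
variables. On answer sequences whose number of ones is within $n^{3/5}$
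of $pn$, the likelihood ratio of $p'$ to $p$ is
$$\exp O\big(\delta n^{3/5}/p+\delta^2n/p\big)=1+O(v^{-1/10}).$$
By Hoeffding's inequality, the remaining sequences have total
$\prob_p$-probability at most $2\exp(-2n^{1/5})$. Hence
\begin{equation}\label{ratio}
\prob_{p'}(\cE_u)\geq(1-Cv^{-1/10})\prob_p(\cE_u)-e^{-3M}.
\end{equation}

Partition space into blocks of side $1000m$, and let
$\eta:=\delta(p/2)^{(1000m)^3}$. By Russo's formula, the probability of
any nontrivial increasing event in a block has derivative at least
$\eta/\delta$ on $[p/2,p]$. So, by Strassen's theorem, raising the
density by $\delta$ stochastically dominates filling each block
independently with probability $\eta$. Apply this in turn to the four
partitions shifted by $250mi(1,1,1)$, for $i=0,1,2,3$. We obtain a
coupling in which $X$ contains a configuration $X'$ of density $p'$,
together with independently filled blocks of all four partitions. Each
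cube $z^{+50m}$ lies in a block of some partition, because each
coordinate rules out at most one shift.

Call a cell bad if it contains a site that is not good for $X'$. This
has probability $o(1)$, since $\delta N^3\to0$, and it has a bounded
range of dependence between cells. There are at most $C^v$ connected
sets of $v$ cells containing $u$. So outside an event of probability
$e^{-v}$, none of these sets has more than $v/100$ bad cells.

If $X'\in\cE_u$, then at least $v/27-1$ of the $v$ explored cells meet
a large spanned subset of $U$. Outside the above event, there are
therefore $cv$ distinct blocks, each containing a cube $z^{+50m}$ with
$z$ as in Lemma \ref{invade} for $X'$. One of these blocks is filled,
except with probability $e^{-cv\eta}\leq\exp(-v^{1/5})$. In that case
$X\in\cN_u$. Also $X\in\cE_u$, since $\cE_u$ is increasing. Thus
$$\prob_p(\cE_u\cap\cN_u)\geq\prob_{p'}(\cE_u)-e^{-3M},$$
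and the lemma follows from (\ref{ratio}).
\end{pf}

\begin{pfof}{Theorem \ref{local}}
If one of the cubes of side $L_0$ is i.s.\ and $\cF_L$ occurs, then
$Q(L)$ is i.s. For the converse, let $v:=\lceil L^{\epsilon/10}\rceil$
and $r:=10vN$. Call a spanned set a {\dof germ} if its diameter lies in
$[N/10,N/5]$. By Theorem \ref{three-dim}(i), a given cell meets a germ
with probability at most $\prob(\cA)\leq L^{-3+o(1)}$. With probability
tending to $1$, the following three statements hold.
\begin{mylist}
\item Each germ in $Q(L)$ lies in one of the cubes of side $L_0$, at
distance more than $r$ from its boundary. (The excluded positions form
a fraction at most $L^{-\epsilon/2}$ of $Q(L)$.)
\item No two disjoint germs in $Q(L)$ are within distance $2r$. (By the
BK inequality, this fails with probability at most
$CL^3r^3\prob(\cA)^2$.)
\item The event $\cE_u\setminus\cN_u$ occurs for no cell $u$ meeting
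$Q(L)$. (Use Lemma \ref{sprinkle}.)
\end{mylist}
Assume these and $\cF_L$, and suppose that $Q(L)$ is i.s. By Lemma
\ref{al} it contains a spanned set $W$ with diameter in $[r,2r]$, and
$W$ contains a germ $W_0$. Let $u$ be a cell meeting $W_0$.

Suppose $\cE_u$ fails. Let $U$ be the final explored set, and let $W_1$
be the union of its large spanned subsets. Then $W_0\subseteq W_1$, and
$W\not\subseteq W_1$ because $\diam U<r$. Add the sites of $W$ in
order, until there is a large component $W'$ not contained in $W_1$.
Each earlier component inside $W'$ is either not large or contained in
$W_1$. If $W'$ met $W_1$, it would lie within distance $N/2$ of $W_1$.
It would then lie in $U$, and hence in $W_1$. So $W'$ is disjoint from
$W_1$, and none of its earlier components is large. Thus $W'$ is a germ
disjoint from $W_0$, contradicting (ii).

Therefore $\cE_u$ occurs, and by (iii) so does $\cN_u$. By (i) and
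$\cF_L$, the cube of side $L_0$ containing $W_0$ is i.s. Finally,
(\ref{poisson}) follows by independence, since
$I(L_0,p)\leq L_0^3\prob(\cA)\to0$.
\end{pfof}

\section{The Window}

Let $L\to\infty$ with $I(L,p)$ bounded away from $0$ and $1$. All
estimates below are uniform in such $p$. Put
$$L_0:=\lfloor\sqrt L\rfloor,\qquad\cB:=\{Q(L_0)\text{ is i.s.}\},\qquad
\Lambda(p):=(L/L_0)^3\,\prob_p(\cB).$$
By (\ref{match}) and (\ref{poisson}), $I(L,p)=1-e^{-\Lambda(p)}+o(1)$.
Writing $w=w(L)$, (\ref{bbm}) and (\ref{match}) give
$$\lambda M/p\sim3\log L\,\log\log L\sim p/w .$$

\begin{lemma}\label{slope}
Uniformly for $0\leq t\leq p^2$ we have
$S_t(\cB)\leq\prob(\cB)\,e^{-(1-o(1))tp/w}$. Moreover
$$\frac{d}{dp}\log\Lambda(p)\geq\frac{1-o(1)}{w}.$$
\end{lemma}

\begin{pf}
Since $\Lambda(p)$ is bounded away from $0$ and $\infty$, we have
$\prob(\cB)=e^{-(1/2+o(1))M}$. The event $\cB$ implies that one of at
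most $L_0^3$ cells of side $N$ meets a germ, and so that the
corresponding translate of $\cA$ occurs. Each of these translates is
independent of all but boundedly many others.

Fix $\eta>0$, and take $\tau<1/2$ and $t_0=\tau p/(2\lambda)$ as in
Theorem \ref{three-dim}(ii). Using the Cauchy--Schwarz inequality for
the dependent pairs,
$$S_{t_0}(\cB)\leq CL_0^3S_{t_0}(\cA)+L_0^6\prob(\cA)^2
\leq\prob(\cB)\,e^{-(1-2\eta)\tau M/2}.$$
Now $\tau M/2=t_0\lambda M/p\sim t_0p/w$. Both claims follow from
(\ref{convex}), since $\eta$ was arbitrary.
\end{pf}

\begin{pfof}{Theorem \ref{main}}
We have $\Lambda(p_\alpha)\to-\log(1-\alpha)$. Integrating the
derivative bound of Lemma \ref{slope} over $[p_\alpha,p_{\alpha'}]$
gives (i).

For (ii), we show that (\ref{bbm}) forces (i) to be sharp on average.
Let $P(u):=p_{1/2}(\lfloor e^u\rfloor)$ and
$\psi(u):=\lambda/(u\log^2u)$, so that
$\psi(u)\sim3w(\lfloor e^u\rfloor)$. Fix $y\neq0$. Apply
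(\ref{poisson}) at $p=P(u+y)$ to both $\lfloor e^u\rfloor$ and
$\lfloor e^{u+y}\rfloor$, with the same $L_0$. As $u\to\infty$ this
gives
\begin{equation}\label{shift}
I\big(\lfloor e^u\rfloor,P(u+y)\big)\to1-2^{-e^{-3y}}.
\end{equation}
Hence, by (i),
$$r_y(u):=\frac{P(u)-P(u+y)}{y\,\psi(u)}\leq1+o(1).$$
On the other hand, by (\ref{bbm}), as $U\to\infty$,
$$\int_U^{U^2}r_y\,\psi
=\frac1y\bigg(\int_U^{U+y}P-\int_{U^2}^{U^2+y}P\bigg)
\sim\frac{\lambda}{2\log U}=\int_U^{U^2}\psi .$$
It follows that $\int_U^{U^2}|r_y-1|\,\psi=o(\int_U^{U^2}\psi)$.

In the variable $\sigma=\log u$ we have
$\psi\,du=\lambda\,d\sigma/\sigma^2$, and $\sigma$ varies by a factor
of two on $[U,U^2]$. So $r_y\to1$ outside a set of $\sigma$ of
asymptotic Lebesgue density zero. By diagonalization, one such set
serves for all rational $y\neq0$. Let $\cL$ consist of the integers
$\lfloor e^u\rfloor$ with $\log u$ outside this set. Each integer $L$
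corresponds to a $\sigma$-interval of length asymptotic to
$1/(L\log L)$, so $\cL$ has density one.

For $L=\lfloor e^u\rfloor\in\cL$ and rational $x\neq0$, we now have
$$P(u-x/3)=p_{1/2}(L)+(x+o(1))\,w(L).$$
Together with (\ref{shift}) and the monotonicity of $I$ in $p$, this
proves (ii) for all real $x$.
\end{pfof}

\begin{pfof}{Theorem \ref{noise}}
Let $p=p_{1/2}(L)$ and $t=x/(3\log L\log\log L)$, so that
$t\sim xw/p$. Put $\theta:=S_t(\cB)/\prob(\cB)$. By Theorem
\ref{local}, the probability that $Q(L)$ is i.s.\ in neither $X$ nor
$X^t$ is
$$\big(1-(2-\theta)\prob(\cB)\big)^{\lfloor L/L_0\rfloor^3}+o(1)
=2^{\theta-2}+o(1).$$
Thus $\kappa_L(t)=2^\theta-1+o(1)$. Lemma \ref{slope} gives
$\theta\leq e^{-x}+o(1)$, which is the upper bound.

The configuration $X\cap X^t$ has density at least
$pe^{-t}=p-(x+o(1))w$. Hence $\theta\geq\Lambda(pe^{-t})/\Lambda(p)$.
Along $\cL$ this ratio tends to $e^{-x}$, by Theorem \ref{main}(ii).
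The final assertion holds because $\kappa_L$ is nonnegative and
decreasing.
\end{pfof}

\section*{Open Problems}
\begin{mylist}
\item Does Theorem \ref{main}(ii) hold along all integers? It would be
enough to match the derivative bound of Lemma \ref{slope} from above.
The difficulty is the early growth of a droplet. Its cost is $o(M)$,
but we have no comparable bound on its pivotal sites.

\item Extend the results to threshold $r$ in $d$ dimensions, for
$3\leq r\leq d$. Formal differentiation suggests the relative width
$(d-r+1)/(d\prod_{i=1}^{r-1}\log_{(i)}L)$, where $\log_{(i)}$ is the
$i$-th iterated logarithm. The proof of Lemma \ref{invade} uses the
fact that the edges of a box are one-dimensional, so that a local trap
can cut them.

\item Can $L^\epsilon$ in Theorem \ref{nucleation}(ii) be replaced by a
power of $\log L$?
\end{mylist}

\end{document}
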